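\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Exact strong rate and exact range of convergence for the Euler--Maruyama approximation of L\'evy-driven SDEs with H\"older drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
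We study the Euler--Maruyama approximation of the stochastic differential equation (SDE)
\[
X_t=x_0+\int_0^t b(s,X_s)\dd s+L_t,\qquad t\in[0,T],
\]
where $b$ is bounded and $\beta$-H\"older continuous in space, and $L$ is a $d$-dimensional L\'evy process of index $\alpha\in(0,2]$, such as a Wiener process or a (truncated) stable process. For all $\beta>1-\alpha/2$ and $p\ge1$, the $L^p$-error is at most of order $n^{-(1/2+\beta/\alpha)\wedge1}$, with a factor $\sqrt{\log n}$ when $\beta=\alpha/2$, plus a term due to the time regularity of $b$. For $d\ge2$ and symmetric $L$, no method using $n$ fixed observations of $L$ has a better order. The range of $\beta$ is also exact in that setting. At $\beta=1-\alpha/2$ the scheme converges, with an order that deteriorates as the drift grows. Below this value we construct a drift for which there is no strong solution and the scheme diverges.
\end{abstract}

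\section{Introduction}

Let $L$ be a $d$-dimensional L\'evy process and consider the SDE
\begin{equation}\label{SDE}
X_t=x_0+\int_0^t b(s,X_s)\dd s+L_t,\qquad x_0\in\real^d,\ t\in[0,T].
\end{equation}
The drift $b:[0,T]\times\real^d\to\real^d$ is bounded, $\beta$-H\"older continuous in space with $\beta\in(0,1)$, and $\eta$-H\"older continuous in time with $\eta\in(0,1]$. The noise has index $\alpha\in(0,2]$ in the sense of condition \eqref{A} below, with $\alpha=2$ for the Wiener process. Put $h=T/n$, $t_k=kh$, and $\kappa_n(s)=t_k$ for $s\in[t_k,t_{k+1})$. The Euler--Maruyama approximation is
\begin{equation}\label{EM}
X^{(n)}_t=x_0+\int_0^t b\big(\kappa_n(s),X^{(n)}_{\kappa_n(s)}\big)\dd s+L_t .
\end{equation}
We say that it has order $\rho$ if the $L^p$-norm of $\sup_t|X_t-X_t^{(n)}|$ is $O(n^{-\rho})$.

Menoukeu Pamen and Taguchi \cite{MT} estimated this error by means of the Kolmogorov equation. For $\eta\ge1/2$ they obtained the order $\beta/2$ for the Wiener process, and the order $(\beta/2)\wedge(1/p)$ for a truncated symmetric $\alpha$-stable process with $\alpha\in(1,2)$ and $\alpha+\beta>2$.

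In the Wiener case, with a time-independent drift, the order was raised to $1/2-\epsilon$ by Dareiotis and Gerencs\'er \cite{DG}, and to $(1+\beta)/2-\epsilon$ by Butkovsky, Dareiotis and Gerencs\'er \cite{BDG1}. Moritoki and Taguchi \cite{MoT} recently extended the latter order to unbounded drifts. Ellinger, M\"uller-Gronbach and Yaroslavtseva \cite{EMY} proved a lower bound of order $(1+\beta)/2$ for all methods based on fixed observations of the noise.

In the jump case, strong well-posedness is known for $\beta>1-\alpha/2$; see Priola \cite{Pr} and Chen, Zhang and Zhao \cite{CZZ}. The order $(\beta/\alpha)\wedge(1/p)$ was obtained for $\alpha\ge1$ in \cite{MX,KS}, and Li and Zhao \cite{LZ1} treated all $\alpha\in(0,2)$, still with an order at most $1/p$. The closest work to ours is that of Butkovsky, Dareiotis and Gerencs\'er \cite{BDG2}. Using stochastic sewing, they proved the order $\big((1/2+\beta/\alpha)\wedge1\big)-\epsilon$ for every $p$, provided that $b$ is time-independent and
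\[
\beta>(1-\alpha/2)\vee(2-2\alpha).
\]
This condition leaves out part of the well-posed range when $\alpha<2/3$, and every $\beta<1$ when $\alpha\le1/2$. For a randomised scheme and $\alpha>1$, see \cite{BWWZ}.

In this paper we first determine the rate on the whole range $\beta>1-\alpha/2$, without the loss of $\epsilon$. Apart from a term $n^{-\eta}$ caused by the time variable, it is
\begin{equation}\label{rate}
\eps_n:=\begin{cases}
n^{-1/2-\beta/\alpha}&\text{if }\beta<\alpha/2,\\
n^{-1}\sqrt{\log(n+1)}&\text{if }\beta=\alpha/2,\\
n^{-1}&\text{if }\beta>\alpha/2.
\end{cases}
\end{equation}
Theorem \ref{T1} is the upper bound. Theorem \ref{T2} is a matching lower bound, logarithm included. The upper bound uses the Kolmogorov equation twice. The first use is the transformation of Zvonkin \cite{Zv}, as in \cite{MT}, which leaves a quadrature error. We condition this error one time step back and write its mean as a sum of frequency-localised functions of the scheme. A second Kolmogorov equation, solved in H\"older spaces of order close to $\alpha/2$, turns that sum into a martingale whose quadratic variation is at most of order $\eps_n^2$.

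Second, we show that $1-\alpha/2$ is the exact threshold for convergence when $d\ge2$. On the threshold the scheme converges polynomially, but no order is valid for all drifts (Theorem \ref{T3}). Below it, strong existence and convergence can both fail (Theorem \ref{T4}). Hess-Childs and Rowan \cite{HR} recently proved pathwise non-uniqueness below the corresponding threshold for Brownian noise and for fractional Brownian noise with Hurst index above $1/2$, and they list stable noise among their open problems. Our example uses their mechanism: a divergence-free drift whose length scale shrinks as $t\downarrow0$ passes the separation of two solutions from each scale to the next.

The paper is organised as follows. Section \ref{S2} contains the notation, the estimates for the noise and for the Kolmogorov equation, and the main theorems. The theorems are proved in Section \ref{S3}.

\section{Preliminaries}\label{S2}

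\subsection{Notations}

We work on a filtered probability space on which $L$ is an $(\cF_t)$-L\'evy process. A \emph{strong solution} of \eqref{SDE} is a solution adapted to the completed filtration of $L$. We use the following notation.
\begin{itemize}
\item $\e_t=\e[\,\cdot\,|\cF_t]$, $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, and $Z^*=\sup_{t\le T}|Z_t|$. The norm $\|\cdot\|_\infty$ of a function is the supremum over all its variables. The standard basis of $\real^d$ is $\be_1,\dots,\be_d$.
\item $C_b^\beta$ is the space of bounded $\beta$-H\"older functions on $\real^d$. The class $\cB_K^\beta$ consists of the measurable drifts with $\sup_t\|b(t,\cdot)\|_{C_b^\beta}\le K$. The class $\cB_K^{\beta,\eta}$ consists of those that also satisfy $|b(t,x)-b(s,x)|\le K|t-s|^\eta$.
\item A measurable function on $[0,T]\times\real^d$ is \emph{regular} if it is smooth in $x$, and it and each of its $x$-derivatives are bounded.
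\item Fix a smooth function $\varphi$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $j\in\mathbb Z$, $S_j$ is the Fourier multiplier $\varphi(2^{-j}\xi)$ in the space variable. Put $\Delta_0=S_0$, $\Delta_j=S_j-S_{j-1}$ for $j\ge1$, and
\[
\|f\|_{(\sigma)}=\sup_{j\ge0}2^{j\sigma}\|\Delta_jf\|_\infty .
\]
\end{itemize}
The \emph{spectrum} of $f$ is the support of its Fourier transform. We use three standard facts \cite[Chapter 2]{BCD}. If the spectrum lies in $\{|\xi|\le\lambda\}$, then $\|\nabla f\|_\infty\le C\lambda\|f\|_\infty$ (Bernstein's inequality). We have $\|f-S_jf\|_\infty\le C2^{-j\beta}\|f\|_{C_b^\beta}$. For non-integer $\sigma>0$, $\|\cdot\|_{(\sigma)}$ is equivalent to the H\"older norm of order $\sigma$.

The positive constants $c$ and $C$ may change from line to line. They depend only on $d,T,K,p,\beta,\eta$, the law of $L$ and the auxiliary exponents fixed below. In particular, they depend neither on $n$ nor on the derivatives of a regular drift.

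\subsection{L\'evy processes: assumption and basic properties}

Write $\e e^{\ii\xi\cdot L_t}=e^{-t\psi(\xi)}$, where
\[
\psi(\xi)=-\ii\gamma\cdot\xi+\tfrac12\xi\cdot Q\xi+\int\big(1-e^{\ii\xi\cdot z}+\ii\xi\cdot z\mathbf 1_{|z|\le1}\big)\nu(\mathrm dz).
\]
Throughout the paper we assume that, for some $\alpha\in(0,2]$ and $c_0,\lambda_*\ge1$,
\begin{equation}\label{A}\tag{A}
c_0^{-1}|\xi|^\alpha\le\re\psi(\xi)\le c_0|\xi|^\alpha\qquad\text{for }|\xi|\ge\lambda_* .
\end{equation}
This covers the Wiener process, all non-degenerate stable processes, and the truncated, tempered and relativistic stable processes. No moment is required. We call $L$ \emph{symmetric} if $\psi$ is real.

Let $P_t$ and $\cL$ be the semigroup and the generator of $L$. Let $B$ be its Gaussian part and $\widetilde N$ its compensated jump measure. For $r\in(0,1]$ put
\[
L^{[r]}_t=B_t+\int_0^t\!\!\int_{|z|\le r}z\widetilde N(\mathrm ds,\mathrm dz),\qquad
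V(r)=\frac{\tr Q}{r^2}+\int\Big(1\wedge\frac{|z|^2}{r^2}\Big)\nu(\mathrm dz).
\]
Then $L-L^{[r]}$ is independent of $L^{[r]}$. It is a compound Poisson process with drift $\gamma_r=\gamma-\int_{r<|z|\le1}z\,\nu(\mathrm dz)$.

\begin{Lem}\label{Lbasic}
Let $a>1$ and $a\ge\alpha$. For $r\in(0,1]$ and $j\ge0$,
\[
V(r)\le Cr^{-\alpha},\qquad|\gamma_r|\le Cr^{1-a},\qquad\|\cL\Delta_jf\|_\infty\le C2^{ja}\|\Delta_jf\|_\infty .
\]
In particular, $Q=0$ if $\alpha<2$, and $\int(1\wedge|z|)^q\nu(\mathrm dz)<\infty$ for $q>\alpha$.
\end{Lem}

\begin{proof}
We have $\re\psi(\xi)\le C(1+|\xi|^\alpha)$ for all $\xi$. Averaging over a centred Gaussian vector $\xi$ with covariance $r^{-2}I$ gives
\[
\frac{\tr Q}{2r^2}+\int\big(1-e^{-|z|^2/2r^2}\big)\nu(\mathrm dz)\le Cr^{-\alpha},
\]
which is the first bound. Summing over dyadic shells gives $|\gamma_r|\le|\gamma|+C\sum_{1\le2^l\le1/r}2^{l(\alpha-1)}\le Cr^{1-a}$. Finally, cut the jumps at $r=2^{-j}$. Taylor's formula and Bernstein's inequality give $\|\cL\Delta_jf\|_\infty\le C(2^j|\gamma_r|+V(r))\|\Delta_jf\|_\infty$.
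\end{proof}

The next lemma removes the large jumps before estimating the kernel, as is done for gradient bounds in \cite{SSW}.

\begin{Lem}\label{Lkernel}
For every $j\ge0$ there is $r\in(0,1]$ such that the semigroup $P'$ of $L^{[r]}$ has the following properties for $\tau\in[0,T]$. The operator $P'_\tau\Delta_j$ is the convolution with a kernel $\Gamma$ satisfying
\begin{equation}\label{kernel}
\int(1+2^j|y|)|\Gamma(y)|\dd y\le Ce^{-c\tau2^{j\alpha}},
\end{equation}
and
\begin{equation}\label{decay}
\|P_\tau\Delta_jf\|_\infty\le\|P'_\tau\Delta_jf\|_\infty\le Ce^{-c\tau2^{j\alpha}}\|\Delta_jf\|_\infty .
\end{equation}
\end{Lem}

\begin{proof}
Take $r=1\wedge A2^{-j}$ and let $\psi'$ be the exponent of $L^{[r]}$. Then $\re\psi'\ge\re\psi-2V(r)$. By \eqref{A} and Lemma \ref{Lbasic} we can fix $A$, and then $j_0\ge1$, such that
\[
\re\psi'(2^j\xi)\ge2c2^{j\alpha}\qquad\text{for }1/4\le|\xi|\le4,\ j\ge j_0 .
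\]
For all $j$, each derivative of $\xi\mapsto\psi'(2^j\xi)$ is bounded on $\{|\xi|\le4\}$ by $C4^jr^2V(r)\le C2^{j\alpha}$.

Let $\chi$ be smooth and supported in the above annulus. For $j\ge j_0$, the derivatives of order at most $d+2$ of $\chi(\xi)e^{-\tau\psi'(2^j\xi)}$ are bounded by $Ce^{-c\tau2^{j\alpha}}$. For $j<j_0$ this holds for $\chi$ supported in $\{|\xi|\le4\}$, because $\tau2^{j\alpha}$ is bounded. Hence the inverse Fourier transform is bounded by $Ce^{-c\tau2^{j\alpha}}(1+|y|)^{-d-2}$.

Taking for $\chi(2^{-j}\cdot)$ the multiplier of $\Delta_j$ gives \eqref{kernel}. Taking it equal to $1$ on the support of that multiplier gives the second inequality in \eqref{decay}. The first holds because $P_\tau$ is $P'_\tau$ composed with a Markov operator.
\end{proof}

Summing \eqref{decay} over $j$ and using Bernstein's inequality, we obtain
\begin{equation}\label{grad}
\|\nabla P_\tau f\|_\infty\le C\tau^{-(1-\beta)/\alpha}\|f\|_{C_b^\beta},\qquad0<\tau\le T .
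\end{equation}

We also recall two martingale inequalities, valid for $p\ge2$. If $(\zeta_k)$ are martingale differences for a filtration $(\mathcal G_k)$, then \cite[Theorem 21.1]{Bu}
\begin{equation}\label{Burk}
\Big\|\max_m\Big|\sum_{k\le m}\zeta_k\Big|\Big\|_p\le C\Big\|\Big(\sum_k\e[|\zeta_k|^2|\mathcal G_{k-1}]\Big)^{1/2}\Big\|_p+C\big\|\max_k|\zeta_k|\big\|_p .
\end{equation}
If $M=\int g\dd B+\iint H\dd\widetilde N$, then the Burkholder--Davis--Gundy and Kunita inequalities \cite[Section 4.4]{Ap} give
\begin{equation}\label{Kunita}
\e\sup_{s\le t}|M_s|^p\le C\e\Big[\Big(\int_0^t\Big(|g|^2\tr Q+\int|H|^2\dd\nu\Big)\dd s\Big)^{p/2}+\int_0^t\!\!\int|H|^p\dd\nu\dd s\Big].
\end{equation}

\subsection{Results on solutions to the Kolmogorov equation}

Let $b$ and $F$ be regular and let $\mu\ge1$. Consider
\begin{equation}\label{Kol}
\partial_tw+\cL w+b\cdot\nabla w-\mu w=-F,\qquad w(T,\cdot)=0 .
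\end{equation}
Let $X^{t,x}$ be the solution of the SDE started from $x$ at time $t$. Since the noise is additive, all $x$-derivatives of $X^{t,x}$ have deterministic bounds. Hence $w(t,x)=\e\int_t^Te^{-\mu(s-t)}F(s,X_s^{t,x})\dd s$ is regular and solves \eqref{Kol} in the time-integrated sense. We always mean this solution.

Suppose that $\mathrm dY_s=(b(s,Y_s)+D_s)\dd s+\mathrm dL_s$, with $D$ bounded and progressively measurable. It\^o's formula gives
\begin{equation}\label{Ito}
w(t,Y_t)-w(0,Y_0)=\int_0^t\big((\mu w-F)(s,Y_s)+\nabla w(s,Y_s)D_s\big)\dd s+M^{w,Y}_t,
\end{equation}
where
\[
M^{w,Y}_t=\int_0^t\nabla w(s,Y_s)\dd B_s+\int_0^t\!\!\int\big(w(s,Y_{s-}+z)-w(s,Y_{s-})\big)\widetilde N(\mathrm ds,\mathrm dz).
\]

The following estimate is of Schauder type. For results of this kind with $\alpha<1$, see \cite{CMP,CZZ,LZ2}. We need right-hand sides measured in norms of negative order, so we include a proof. It combines the freezing of the drift along a flow \cite{CMP} with Duhamel's formula for dyadic blocks \cite{HWZ}. Here the flow carries the large jumps.

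\begin{Thm}\label{Schauder}
Let $\alpha+\beta>1$, let $b\in\cB_K^\beta$ be regular, and let $1-\beta<\sigma<\alpha+\beta$. There are constants $\mu_0$ and $C$ such that, for all $\mu\ge\mu_0$ and all regular $F$,
\[
\|w\|_{(\sigma)}\le C\sup_{j\ge0}\frac{2^{j\sigma}}{\mu+2^{j\alpha}}\|\Delta_jF\|_\infty .
\]
\end{Thm}

\begin{proof}
Fix $j,t,x$, and take $r$, $P'$ and $\Gamma$ from Lemma \ref{Lkernel}. Put $L''=L-L^{[r]}$, and let $\Theta$ solve $\Theta_s=x+\int_t^sb(q,\Theta_q)\dd q+L''_s-L''_t$. It\^o's formula for $e^{-\mu(s-t)}P'_{s-t}\Delta_jw(s,\Theta_s)$ and \eqref{Kol} give
\[
\Delta_jw(t,x)=\e\int_t^Te^{-\mu(s-t)}P'_{s-t}\Delta_j\Big[F(s,\cdot)+\big(b(s,\cdot)-b(s,\Theta_s)\big)\cdot\nabla w(s,\cdot)\Big](\Theta_s)\dd s .
\]
Write $w=\sum_i\Delta_iw$ and $A_i=\|\Delta_iw\|_\infty$. We claim that, for every $y$ and with the time variable suppressed,
\[
\big|P'_\tau\Delta_j[(b-b(y))\cdot\nabla\Delta_iw](y)\big|\le Ce^{-c\tau2^{j\alpha}}2^{i-\beta(i\vee j)}A_i .
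\]
For $i\le j+3$ this follows from \eqref{kernel} and $|b(y')-b(y)|\le K|y'-y|^\beta$. For $i\ge j+4$, the function $(S_{i-3}b-b(y))\cdot\nabla\Delta_iw$ has spectrum in $\{|\xi|\ge2^{j+2}\}$, so $\Delta_j$ annihilates it. The claim then follows from $\|b-S_{i-3}b\|_\infty\le C2^{-i\beta}$.

Integrating in $s$, we get
\begin{equation}\label{blocks}
A_j\le\frac C{\mu+2^{j\alpha}}\Big(\|\Delta_jF\|_\infty+\sum_{i\ge0}2^{i-\beta(i\vee j)}A_i\Big).
\end{equation}
Since $\sigma>1-\beta$, the sum is at most $C(j+1)2^{j(\sigma\vee1-\sigma-\beta)}\|w\|_{(\sigma)}$, and $\|w\|_{(\sigma)}<\infty$ by regularity. Since $\sigma\vee1<\alpha+\beta$,
\[
\sup_j\frac{(j+1)2^{j(\sigma\vee1-\beta)}}{\mu+2^{j\alpha}}\longrightarrow0\qquad(\mu\to\infty).
\]
So for large $\mu$ we can multiply \eqref{blocks} by $2^{j\sigma}$ and absorb the last term.
\end{proof}

\begin{Cor}\label{Zvonkin}
Let $\alpha+\beta>1$. There is $\mu\le C$ such that, for every regular $b\in\cB_K^\beta$, the solution $u$ of \eqref{Kol} with $F=b$ satisfies $\|\nabla u\|_\infty\le1/2$ and $\|u\|_{(\alpha+\beta)}\le C$.
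\end{Cor}

\begin{proof}
Take $\sigma\in(1,\alpha+\beta)$. Theorem \ref{Schauder} shows that $\|u\|_{(\sigma)}\to0$ as $\mu\to\infty$, uniformly in $b$. This gives the first bound. The sum in \eqref{blocks} is at most $C2^{-j\beta}\|u\|_{(\sigma)}$, which gives the second.
\end{proof}

\subsection{Main theorems}

Besides \eqref{EM}, we consider the scheme in which only the space variable is frozen:
\[
Y^{(n)}_t=x_0+\int_0^tb\big(s,Y^{(n)}_{\kappa_n(s)}\big)\dd s+L_t .
\]
It coincides with $X^{(n)}$ when $b$ does not depend on time. Recall the rate $\eps_n$ from \eqref{rate}.

\begin{Thm}\label{T1}
Let $d\ge1$, $\alpha\in(0,2]$, $1-\alpha/2<\beta<1$ and $b\in\cB_K^\beta$. Then \eqref{SDE} has a pathwise unique strong solution, and for all $p\ge1$ and $n\ge1$,
\[
\Big\|\sup_{0\le t\le T}\big|X_t-Y_t^{(n)}\big|\Big\|_p\le C\eps_n .
\]
If $b\in\cB_K^{\beta,\eta}$, then also
\[
\Big\|\sup_{0\le t\le T}\big|X_t-X_t^{(n)}\big|\Big\|_p\le C(\eps_n+n^{-\eta}).
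\]
\end{Thm}

\begin{Rem}
For the Wiener process $\eps_n=n^{-(1+\beta)/2}$, which matches the lower bound of \cite{EMY} for $d=1$. For $\alpha\le1$ we always have $\eps_n=1/n$. The term $n^{-\eta}$ cannot be dropped. Indeed, for $\eta<1$ and $b(t,x)=\sum_{j\ge0}2^{-j\eta}\cos(2^{j+1}\pi t/T)\be_1$, we have $|X_T-X_T^{(n)}|\ge Tn^{-\eta}$ whenever $n$ is a power of $2$.
\end{Rem}

\begin{Thm}\label{T2}
Let $d\ge2$, let $L$ be symmetric, and let $1-\alpha/2<\beta<1$. There are a time-independent drift $b\in C_b^\beta$ and $c>0$ such that, for all $n\ge1$, all $\tau_1,\dots,\tau_n\in[0,T]$ and all Borel functions $g$,
\[
\e\big|X_T-g(L_{\tau_1},\dots,L_{\tau_n})\big|\ge c\,\eps_n .
\]
\end{Thm}

\begin{Thm}\label{T3}
Let $\alpha<2$ and $\beta=1-\alpha/2$.
\begin{itemize}
\item[(i)] For $b\in\cB_K^\beta$, the SDE \eqref{SDE} has a pathwise unique strong solution. For all $K$ and $\eta$ there are $\rho,C>0$ such that $\|(X-X^{(n)})^*\|_2\le Cn^{-\rho}$ for all $b\in\cB_K^{\beta,\eta}$ and $n\ge1$.
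\item[(ii)] Let $d\ge2$ and let $L$ be symmetric. For every $\rho>0$ there is $K$ such that, for all large $n$,
\[
\sup_{b\in\cB_K^{\beta,1}}\e\,(X-X^{(n)})^*\ge\tfrac14n^{-\rho}.
\]
\end{itemize}
\end{Thm}

\begin{Thm}\label{T4}
Let $d\ge2$ and $\alpha<2$, and let $L$ be symmetric. There is a drift $b$ such that $t\mapsto b(t,\cdot)$ is infinitely differentiable from $[0,T]$ to $C_b^\beta$ for every $\beta\in(0,1-\alpha/2)$, and such that the following holds for every $x_0$. The SDE \eqref{SDE} has no strong solution, and no subsequence of $(X^{(n)})$ converges in probability uniformly on $[0,T]$.
\end{Thm}

\begin{Rem}
The drift in Theorem \ref{T4} is bounded and continuous, so weak solutions exist. By the Yamada--Watanabe theorem, pathwise uniqueness therefore fails. We do not decide whether such an example can be time-independent, and our negative results do not cover $d=1$.
\end{Rem}

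\section{Proof of main theorems}\label{S3}

The difference of two solutions, or of a solution and a scheme, is bounded by $2KT$. We may therefore assume that $h\le1/2$ and $p\ge2$. Given $a>1$ with $a\ge\alpha$, put $\delta=h^{1/a}$ and, for $q>0$,
\[
\omega(q)=\begin{cases}\delta^q&\text{if }q<a,\\ h\log(1/h)&\text{if }q=a,\\ h&\text{if }q>a.\end{cases}
\]
The random variables $\ell_k=1\wedge\big(h+\sup_{s\le h}|L_{t_k+s}-L_{t_k}|\big)$, $0\le k<n$, are i.i.d., and
\begin{equation}\label{incr}
1\wedge|Y^{(n)}_s-Y^{(n)}_{s'}|\le C\ell_k\qquad\text{for }s,s'\in[t_k,t_{k+1}].
\end{equation}

\begin{Lem}\label{Lell}
For $q>0$, we have $\e\ell_0^q\le C\omega(q)$ and $\|h\sum_k\ell_k^q\|_p\le C\omega(q)$.
\end{Lem}

\begin{proof}
Let $r\in(0,1)$. If $\ell_0>r$, then $L$ has a jump larger than $r$ in $[0,h]$, or $h(1+|\gamma_r|)>r/2$, or $\sup_{s\le h}|L_s^{[r]}|>r/2$. Doob's inequality and Lemma \ref{Lbasic} give $\p(\ell_0>r)\le C(1\wedge hr^{-a})$. Integrating against $qr^{q-1}\dd r$ proves the first bound. Since $\ell_k\le1$, inequality \eqref{Burk} gives
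\[
\Big\|h\sum_k(\ell_k^q-\e\ell_k^q)\Big\|_p\le C(h\,\e\ell_0^q)^{1/2}+Ch\le C\omega(q).\qedhere
\]
\end{proof}

When $\beta>1-\alpha/2$, we fix the exponents $a$ and $\theta$ as follows.
\begin{itemize}
\item If $\alpha>1$, then $a=\alpha$. If $\alpha\le1$, then $1<a<\beta+\alpha/2$.
\item If $\alpha=2$, then $\theta=1$. If $\alpha<2$, then $\alpha/2<\theta<1\wedge(\alpha+\beta-1)$ and $\beta+\theta\ne a$.
\end{itemize}
The function $u$ of Corollary \ref{Zvonkin} then satisfies
\begin{equation}\label{Gholder}
|\nabla u(t,x)-\nabla u(t,y)|\le C(1\wedge|x-y|)^\theta .
\end{equation}

\begin{Lem}\label{Lstab}
Let $\beta\ge1-\alpha/2$, let $b\in\cB_K^\beta$ be regular, and let $X$ solve \eqref{SDE}. Let $Y_t=x_0+\int_0^t(b(s,Y_s)+D_s)\dd s+L_t$, with $D$ progressively measurable and $|D|\le2K$. Put
\[
G=I+\nabla u,\qquad R_t=\int_0^tG(s,Y_s)D_s\dd s .
\]
If $\beta>1-\alpha/2$, then $\|(X-Y)^*\|_p\le C\|R^*\|_p$. If $\beta=1-\alpha/2$, then $\|(X-Y)^*\|_2\le C\|R^*\|_2^{\rho_0}$ for a constant $\rho_0>0$.
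\end{Lem}

\begin{proof}
The process $Z=X-Y$ is bounded by $4KT$. Apply \eqref{Ito} with $w=u$ to $X$ and to $Y$, and subtract:
\[
Z_t+u(t,X_t)-u(t,Y_t)=\mu\int_0^t\big(u(s,X_s)-u(s,Y_s)\big)\dd s-R_t+M_t,\qquad M=M^{u,X}-M^{u,Y}.
\]
Hence $|Z_t|\le\mu\int_0^t|Z_s|\dd s+2|R_t|+2|M_t|$. The jump integrand of $M$ is
\[
H=u(s,X_{s-}+z)-u(s,X_{s-})-u(s,Y_{s-}+z)+u(s,Y_{s-}).
\]

Suppose $\beta>1-\alpha/2$. By \eqref{Gholder}, $|H|\le C|Z_{s-}|(1\wedge|z|)^\theta$, and $\int(1\wedge|z|)^{2\theta}\dd\nu<\infty$. The Gaussian integrand is present only if $\alpha=2$, and is then bounded by $C|Z_s|$. Thus \eqref{Kunita} gives $\e\sup_{s\le t}|M_s|^p\le C\int_0^t\e|Z_s|^p\dd s$, and Gronwall's inequality applies.

Suppose $\beta=1-\alpha/2$. Then $Q=0$ and $\nabla u$ is $\alpha/2$-H\"older continuous. With $r=|Z_{s-}|$ we have
\[
|H|\le C\min\big\{r(1\wedge|z|)^{\alpha/2},\ |z|r^{\alpha/2},\ 1\wedge|z|\big\}.
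\]
If $r\le1$, use the first bound for $|z|>r$ and the second for $|z|\le r$. If $r>1$, use the third. Lemma \ref{Lbasic} then gives $\int|H|^2\dd\nu\le C\varpi(r^2)$, where $\varpi(x)=x\log(e+1/x)$ is increasing and concave. By Jensen's inequality, the bounded function $y(t)=\e\sup_{s\le t}|Z_s|^2$ satisfies
\[
y(t)\le C\|R^*\|_2^2+C\int_0^t\varpi(y(s))\dd s .
\]
Bihari's inequality yields $y(T)\le C\|R^*\|_2^{2\rho_0}$ with $\rho_0=e^{-CT}$.
\end{proof}

\paragraph{Reduction to regular drifts.}
Let $b\in\cB_K^\beta$ with $\beta\ge1-\alpha/2$. Its mollifications $b^m$ in space are regular, lie in $\cB_K^\beta$ and converge uniformly to $b$. By Lemma \ref{Lstab}, the corresponding solutions form a Cauchy sequence, whose limit is a strong solution of \eqref{SDE}. By the same lemma, every solution of \eqref{SDE} equals this limit. Passing to the limit in the lemma also shows that the solutions $X,X'$ for two drifts $b,b'\in\cB_K^\beta$ satisfy
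\begin{equation}\label{stab}
\|(X-X')^*\|_p\le C\|b-b'\|_\infty\qquad\text{if }\beta>1-\alpha/2 .
\end{equation}
If $\beta=1-\alpha/2$, the same holds with $p=2$ and $\|b-b'\|_\infty^{\rho_0}$ on the right.

For fixed $n$, the scheme $Y^{(n)}$ for $b^m$ converges uniformly to that for $b$, by induction on the steps. So it suffices to estimate $X-Y^{(n)}$ for regular $b$. Finally, $X^{(n)}$ is the scheme $Y^{(n)}$ for the drift $b'(s,x)=b(\kappa_n(s),x)$, and $\|b-b'\|_\infty\le Kh^\eta$ for $b\in\cB_K^{\beta,\eta}$. By \eqref{stab}, the bounds for $X^{(n)}$ follow from those for $Y^{(n)}$.

\subsection{Proof of Theorem \ref{T1}}

Let $b$ be regular, and put $Y=Y^{(n)}$ and $D_s=b(s,Y_{\kappa_n(s)})-b(s,Y_s)$. By Lemma \ref{Lstab} we have to show that $\|R^*\|_p\le C\eps_n$. Note that $|D_s|\le C\ell_k^\beta$ on $[t_k,t_{k+1})$, and that $\omega(\beta)=\delta^\beta$ and $\omega(\theta)=\delta^\theta$. Set
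\[
m_j=2^{-j\beta}(1\wedge h2^{ja}),\qquad j\ge0 .
\]
Splitting the sum at $2^j=1/\delta$ gives
\begin{equation}\label{geom}
\sum_{j\ge0}2^{-jq}(1\wedge h2^{ja})\le C\omega(q),\qquad q>0 .
\end{equation}
We also have
\begin{equation}\label{budget}
h+\delta^{\beta+\theta}+\omega(\beta+\theta)+\big(h\,\omega(2\beta)\big)^{1/2}+\Big(\sum_j2^{-j\alpha}m_j^2\Big)^{1/2}\le C\eps_n .
\end{equation}
Indeed, if $\alpha\le1$, then $a$ is smaller than each of $2\beta$, $\beta+\theta$ and $\beta+\alpha/2$. As $m_j\le h2^{j(a-\beta)}$, every term is $O(h)$. If $\alpha>1$, then $\delta^{\beta+\theta}\le h^{1/2+\beta/\alpha}$, $\omega(\beta+\theta)\le h+\delta^{\beta+\theta}$ and $h\omega(2\beta)\le C\eps_n^2$. Moreover $2^{-j\alpha}m_j^2\le h2^{-2j\beta}(1\wedge h2^{j\alpha})$, so \eqref{geom} bounds the last sum by $Ch\omega(2\beta)$.

The next lemma is the second use of the Kolmogorov equation.

\begin{Lem}\label{Lcorr}
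Let $F_j$, $j\ge0$, be measurable functions on $[0,T]\times\real^d$ with $\|F_j\|_\infty\le Cm_j$. Assume that $F_j(t,\cdot)$ has spectrum in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$ for $j\ge1$, and in $\{|\xi|\le4\}$ for $j=0$. Then $F=\sum_jF_j$ satisfies
\[
\Big\|\sup_{t\le T}\Big|\int_0^tF(s,Y_s)\dd s\Big|\Big\|_p\le C\eps_n .
\]
\end{Lem}

\begin{proof}
Since $\sum_jm_j<\infty$, we may assume that only finitely many $F_j$ are non-zero. Each $F_j$ is regular by Bernstein's inequality. Because $\beta>1-\alpha/2$, we can choose $\epsilon>0$ such that the numbers $\alpha/2\pm\epsilon$ and $1\pm\epsilon$ lie in $(1-\beta,\alpha+\beta)$. If $\alpha<2$, we also require $\alpha/2+\epsilon<1$. Fix $\mu$ such that Theorem \ref{Schauder} applies to these exponents.

Let $w_j$ solve \eqref{Kol} with right-hand side $-F_j$, and let $w=\sum_jw_j$. As $\Delta_iF_j=0$ for $|i-j|>3$,
\begin{equation}\label{wj}
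\|w_j\|_{(\sigma)}\le C2^{j(\sigma-\alpha)}m_j,\qquad\sigma\in\{\alpha/2\pm\epsilon,\ 1\pm\epsilon\}.
\end{equation}
The exponents $1\pm\epsilon$ give $\|\nabla\Delta_iw_j\|_\infty\le C2^{-\epsilon|i-j|}2^{j(1-\alpha)}m_j$. Since $\theta\le\alpha+\beta-1$, \eqref{geom} yields
\begin{equation}\label{gradw}
\|\nabla w\|_\infty\le C\sum_j2^{j(1-\alpha)}m_j\le C\delta^\theta .
\end{equation}
Put $c_j=2^{-j\alpha/2}m_j$. The exponent $\alpha/2-\epsilon$ and \eqref{budget} give $\|w\|_\infty\le C\sum_j2^{-j\epsilon}c_j\le C\eps_n$. We claim that
\begin{equation}\label{QV}
\|\nabla w\|_\infty^2\tr Q+\int\sup_{t,x}|w(t,x+z)-w(t,x)|^2\nu(\mathrm dz)\le C\eps_n^2 .
\end{equation}

If $\alpha=2$, the sum in \eqref{gradw} is at most $C\omega(\beta+1)\le C\eps_n$, and \eqref{QV} follows. If $\alpha<2$, then $Q=0$, and the set $\{|z|>1\}$ contributes at most $C\|w\|_\infty^2$. For $l\ge0$ and $2^{-l-1}<|z|\le2^{-l}$, the exponents $\alpha/2\pm\epsilon$ in \eqref{wj} give
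\[
|w(t,x+z)-w(t,x)|\le C2^{-l\alpha/2}\sum_j2^{-\epsilon|j-l|}c_j .
\]
This shell has $\nu$-measure at most $C2^{l\alpha}$. By Young's convolution inequality, the shells contribute at most $C\sum_jc_j^2\le C\eps_n^2$. This proves \eqref{QV}.

The jump integrand of $M^{w,Y}$ is bounded by $2\|w\|_\infty\le C\eps_n$. Hence \eqref{Kunita} and \eqref{QV} give $\|(M^{w,Y})^*\|_p\le C\eps_n$. By \eqref{gradw} and Lemma \ref{Lell},
\[
\Big\|\int_0^T|\nabla w(s,Y_s)D_s|\dd s\Big\|_p\le C\delta^{\theta+\beta}\le C\eps_n .
\]
The assertion now follows from \eqref{Ito}.
\end{proof}

The interval $[0,h]$ contributes at most $Ch$ to $R$. In what follows, $s\in[t_k,t_{k+1})$ with $k\ge1$, and we write
\[
r=s-h\in[t_{k-1},t_k),\qquad f=b(s,\cdot),\qquad U_s=G(s,Y_r)D_s .
\]
We replace the integrand $G(s,Y_s)D_s$ of $R$ in four steps.

\medskip\noindent\emph{Step 1: freezing the weight.}
By \eqref{Gholder} and \eqref{incr}, $|G(s,Y_s)D_s-U_s|\le C(\ell_{k-1}+\ell_k)^{\theta+\beta}$. By Lemma \ref{Lell}, the time integral of this bound has $L^p$-norm at most $C\omega(\beta+\theta)\le C\eps_n$.

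\medskip\noindent\emph{Step 2: conditioning one step back.}
The variable $\zeta_k=\int_{t_k}^{t_{k+1}}(U_s-\e_{s-h}U_s)\dd s$ is $\cF_{t_{k+1}}$-measurable, and
\[
\e_{t_{k-1}}\zeta_k=0,\qquad|\zeta_k|\le Ch,\qquad\e_{t_{k-1}}|\zeta_k|^2\le Ch^2\omega(2\beta).
\]
Apply \eqref{Burk} separately to even and to odd $k$. An incomplete step contributes at most $Ch$, so
\[
\Big\|\sup_{h\le t\le T}\Big|\int_h^t(U_s-\e_{s-h}U_s)\dd s\Big|\Big\|_p\le C\big(h\,\omega(2\beta)\big)^{1/2}+Ch\le C\eps_n .
\]

\medskip\noindent\emph{Step 3: computing the conditional mean.}
Let $v_{q,t}(x)=\int_q^tb(q',x)\dd q'$, and let $t\in\{t_k,s\}$. It\^o's formula for $q\mapsto P_{t-q}f(Y_q+v_{q,t}(Y_r))$ on $[r,t]$, together with \eqref{grad}, gives
\[
\big|\e_rf(Y_t)-P_{t-r}f(Y_r+v_{r,t}(Y_r))\big|\le C\int_r^t(t-q)^{-(1-\beta)/\alpha}\,\e_r\big|b(q,Y_{\kappa_n(q)})-b(q,Y_r)\big|\dd q .
\]
If $\kappa_n(q)=t_{k-1}$, the difference of drifts is $\cF_r$-measurable and at most $C\ell_{k-1}^\beta$. If $\kappa_n(q)=t_k$, its conditional expectation is at most $C\e\ell_0^\beta\le C\delta^\beta$. Moreover
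\[
\int_r^t(t-q)^{-(1-\beta)/\alpha}\dd q\le Ch^{(\alpha+\beta-1)/\alpha}\le C\delta^\theta .
\]
For $r\in[0,T-h)$, with $s$, $k$ and $f$ determined by $r$ as above, define
\[
\Phi_j(r;x,y)=G(s,x)\Big\{P_{t_k-r}\Delta_jf\big(y+v_{r,t_k}(x)\big)-P_h\Delta_jf\big(y+v_{r,s}(x)\big)\Big\}.
\]
Put $\Phi_j=0$ for $r\ge T-h$. We have shown that
\[
\Big|\e_rU_s-\sum_j\Phi_j(r;Y_r,Y_r)\Big|\le C\delta^\theta(\ell_{k-1}^\beta+\delta^\beta).
\]
The time integral of the right side has $L^p$-norm at most $C\delta^{\theta+\beta}\le C\eps_n$.

\medskip\noindent\emph{Step 4: localising in frequency.}
The expression in braces is bounded by $2\|\Delta_jf\|_\infty$. By Lemma \ref{Lbasic} and Bernstein's inequality, it is also bounded by $Ch(2^{ja}+2^j)\|\Delta_jf\|_\infty$. Hence it is at most $Cm_j$, and so is $|\Phi_j|$.

With $\tau=t-r\le h$, we have $|v_{r,t}(x)-v_{r,t}(x')|\le K\tau|x-x'|^\beta$. By \eqref{decay} and $a\ge\alpha$,
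\[
\tau\|\nabla P_\tau\Delta_jf\|_\infty\le C2^{j(1-\beta)}\tau e^{-c\tau2^{j\alpha}}\le C2^{j(1-\beta-\alpha)}(1\wedge h2^{j\alpha})\le C2^{j(1-\alpha)}m_j .
\]
Together with \eqref{Gholder}, this gives
\begin{equation}\label{slow}
|\Phi_j(r;x,y)-\Phi_j(r;x',y)|\le Cm_j\big(|x-x'|^\theta+2^{j(1-\alpha)}|x-x'|^\beta\big).
\end{equation}

Apply $S_{j-3}$ to $\Phi_j$ in the variable $x$, then put $y=x$, and call the result $F_j(r,x)$. Before the restriction to the diagonal, the spectrum in $x$ lies in $\{|\xi|\le2^{j-2}\}$, and the spectrum in $y$ lies in the support of the multiplier of $\Delta_j$. The spectrum of $F_j$ lies in the sum of these two sets. Thus the $F_j$ satisfy the hypotheses of Lemma \ref{Lcorr}.

The kernel of $S_{j-3}$ has integral one and is a Schwartz function rescaled to length $2^{-j}$. So \eqref{slow} gives
\[
\sum_j|\Phi_j(r;x,x)-F_j(r,x)|\le C\sum_jm_j\big(2^{-j\theta}+2^{-j(\alpha+\beta-1)}\big)\le C\omega(\beta+\theta)\le C\eps_n .
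\]
What remains of $R_t$ is $\int_0^{t-h}\sum_jF_j(r,Y_r)\dd r$, and Lemma \ref{Lcorr} bounds it. Hence $\|R^*\|_p\le C\eps_n$.\qed

\subsection{Proof of Theorem \ref{T2}}

The next lemma serves all three negative results. Fix $\phi\in C_c^\infty(0,1)$ with $0\le\phi\le1$ and $\phi=1$ on $[1/4,3/4]$.

\begin{Lem}\label{Losc}
Let $L$ be symmetric, let $L^i$ be one of its coordinates, and let $\lambda\ge\lambda_*$ and $\tau>0$.
\begin{itemize}
\item[(i)] The law of $\lambda L^i_\tau$ modulo $2\pi$ has a density with respect to the uniform law. This density differs from $1$ by at most $C\tau^{-1/\alpha}\lambda^{-1}$.
\item[(ii)] If $\tau\lambda^\alpha\ge1$, then $J=\int_0^\tau\phi(r/\tau)e^{\ii\lambda L_r^i}\dd r$ satisfies $\e|J|^2\ge c\tau\lambda^{-\alpha}$ and $\e|J|^4\le C\tau^2\lambda^{-2\alpha}$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) The moduli of the Fourier coefficients with non-zero index sum to at most
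\[
2\sum_{l\ge1}e^{-\tau(l\lambda)^\alpha/c_0}\le2\int_0^\infty e^{-\tau(y\lambda)^\alpha/c_0}\dd y=C\tau^{-1/\alpha}\lambda^{-1}.
\]
(ii) Put $\varkappa=\psi(\lambda\be_i)$, which is comparable to $\lambda^\alpha$. Then $\e|J|^2=\iint\phi(r/\tau)\phi(r'/\tau)e^{-\varkappa|r-r'|}\dd r\dd r'\ge c\tau\lambda^{-\alpha}$. Expand $|J|^4$ and order the times as $r_1<\dots<r_4$. The increments over $[r_1,r_2]$ and $[r_3,r_4]$ appear with coefficient $\pm\lambda$, so the expectation of the integrand is at most $e^{-\varkappa(r_2-r_1)-\varkappa(r_4-r_3)}$. Hence $\e|J|^4\le24\tau^2\varkappa^{-2}$.
\end{proof}

As in \cite{EMY}, we take a Weierstrass function and couple two noises with the same observations, a technique introduced in \cite{MY}. Our coupling is time reversal. Let
\[
b(x)=f(x_1)\be_2,\qquad f(y)=\sum_{j\ge j_0}2^{-j\beta}\cos(2^jy).
\]
By Lemma \ref{Losc}(i), we can choose $j_0$ such that $2^{j_0}\ge\lambda_*$ and such that, for $s\ge T/2$, the law of $2^{j_0}X_s^1$ modulo $2\pi$ dominates half the uniform law. Here $X^1=x_0^1+L^1$, and $X^2_T=x_0^2+L_T^2+I$ with $I=\int_0^Tf(X_s^1)\dd s$.

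The minimal error is non-increasing in $n$, so we may assume that $n$ is large. Add the points $t_k$ to the observation times. We get a partition $0=s_0<\dots<s_N=T$ with $N\le2n$ and $h_k:=s_{k+1}-s_k\le T/n$. Let $\mathcal G=\sigma(L_{s_0},\dots,L_{s_N})$ and $\bar I=I-\e[I|\mathcal G]$. Any $\mathcal G$-measurable approximation of $X_T$ has $L^1$-error at least $\frac12\|\bar I\|_1$.

Since $X_T^{(n)}$ is $\mathcal G$-measurable, Theorem \ref{T1} gives $\|\bar I\|_4\le C\eps_n$. By H\"older's inequality, $\|\bar I\|_2^2\le\|\bar I\|_1^{2/3}\|\bar I\|_4^{4/3}$. It therefore suffices to show that $\|\bar I\|_2\ge c\eps_n$.

For given $k$ put $\Lambda_r=L^1_{s_k+r}-L^1_{s_k}$, and define
\[
I_k=\int_0^{h_k}f(X^1_{s_k}+\Lambda_r)\dd r,\qquad\widetilde I_k=\int_0^{h_k}f(X^1_{s_k}+\Lambda_{h_k}-\Lambda_r)\dd r .
\]
The $I_k$ are conditionally independent given $\mathcal G$. Reversing the increments of $L$ on $[s_k,s_{k+1}]$ preserves both the law of $L$ and the observations. Hence $I_k$ and $\widetilde I_k$ have the same conditional law given $\mathcal G$, and
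\[
\e\bar I^2=\sum_k\e\big|I_k-\e[I_k|\mathcal G]\big|^2\ge\frac14\sum_k\e|I_k-\widetilde I_k|^2 .
\]
We have $I_k-\widetilde I_k=\sum_j2^{-j\beta}\re(e^{\ii2^jX^1_{s_k}}W_j)$, where the variables
\[
W_j=\int_0^{h_k}\big(e^{\ii2^j\Lambda_r}-e^{\ii2^j(\Lambda_{h_k}-\Lambda_r)}\big)\dd r
\]
are independent of $X^1_{s_k}$. For $s_k\ge T/2$, the choice of $j_0$ and Parseval's identity give
\[
\e|I_k-\widetilde I_k|^2\ge\frac14\sum_j2^{-2j\beta}\e|W_j|^2 .
\]
With $\varkappa=\psi(2^j\be_1)$, independence of the increments gives
\begin{align*}
\e|W_j|^2&=2\iint_{[0,h_k]^2}\big(e^{-\varkappa|r-r'|}-e^{-\varkappa(h_k-|r-r'|)}\big)\dd r\dd r'\\
&=4\int_0^{h_k/2}(h_k-2r)\big(e^{-\varkappa r}-e^{-\varkappa(h_k-r)}\big)\dd r\ge\tfrac23\varkappa h_k^3e^{-\varkappa h_k}.
\end{align*}
This is at least $c2^{j\alpha}h_k^3$ when $2^{j\alpha}\le n$. The intervals with $s_k\ge T/2$ number at most $2n$ and have total length at least $T/4$. So the sum of their $h_k^3$ is at least $cn^{-2}$. Therefore
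\[
\e\bar I^2\ge cn^{-2}\sum_{j\ge j_0,\ 2^{j\alpha}\le n}2^{j(\alpha-2\beta)}\ge c\eps_n^2 .
\]
This proves Theorem \ref{T2}.\qed

\subsection{Proof of Theorem \ref{T3}}

\emph{Part (i).} Existence and uniqueness were proved after Lemma \ref{Lstab}. For regular $b$ and $Y=Y^{(n)}$, Lemma \ref{Lell} with $a=2$ gives $\|R^*\|_2\le C\|h\sum_k\ell_k^\beta\|_2\le Ch^{\beta/2}$. Lemma \ref{Lstab} and the reduction to regular drifts give the assertion with $\rho=\rho_0\min\{\beta/2,\eta\}$.

\medskip\noindent\emph{Part (ii).} We use alternating shears with random phases, a device that goes back to Pierrehumbert \cite{Pi}. The Bessel function $\mathcal J_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{\ii x\cos\vartheta}\dd\vartheta$ satisfies
\begin{equation}\label{Bessel}
|\mathcal J_0(x)|\le(1+cx^2)^{-1/4}.
\end{equation}
Indeed, $\mathcal J_0(x)=1-x^2/4+O(x^4)$ near $0$, $|\mathcal J_0(x)|<1$ for $x\ne0$, and $\mathcal J_0(x)=O(|x|^{-1/2})$ at infinity.

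Let $S=y+\sum_l\sigma_l\cos\vartheta_l$, with independent uniform phases $\vartheta_l$ and $\sigma^2=\sum_l\sigma_l^2>0$. By \eqref{Bessel}, $|\e e^{\ii\xi S}|\le(1+c\xi^2\sigma^2)^{-1/4}$. Esseen's inequality $\p(|S|\le x)\le Cx\int_{|\xi|\le1/x}|\e e^{\ii\xi S}|\dd\xi$ then gives $\p(|S|\le x)\le C(x/\sigma)^{1/2}$. Hence
\begin{equation}\label{neg}
\e|S|^{-1/4}\le C\sigma^{-1/4}.
\end{equation}

Let $n$ be large and $N=\lfloor(\rho/2)\log_2n\rfloor$, so that $4^{-N}\ge n^{-\rho}$. Divide $[T/2,T]$ into $N$ equal stages, and each stage into $N^2$ pieces of length $\tau=T/(2N^3)$. Put $i(k)=1$ for odd $k$ and $i(k)=2$ for even $k$. Let $b'=0$ on $[0,T/2]$. On the $m$-th piece $[r,r+\tau]$ of stage $k$, let
\[
b'(t,x)=A\,\phi\Big(\frac{t-r}\tau\Big)\sum_{j=N+1}^{2N}2^{-j\beta}\cos\big(2^jx_{i(k)}+\vartheta_{kmj}\big)\be_{i(k+1)} .
\]
The phases are independent, uniform and independent of $L$. The amplitude $A$ is chosen below, and the constants in this proof do not depend on it. Put
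\[
b(t,x)=b'(t,x)+\min\{t,h-t\}^+\be_1 .
\]
Since $\tau^{-1}2^{-N\beta}\to0$, both drifts lie in $\cB_K^{\beta,1}$ with $K=C(A+1)$ for large $n$. They agree at the grid times, so they have the same Euler--Maruyama approximation.

Let $Z=X-X'$ be the difference of the two solutions. Let $z_k$ be its coordinate $i(k)$ at the start of stage $k$, with $z_{N+1}$ taken at time $T$. Then $z_1=h^2/4$. During stage $k$, coordinate $i(k)$ of both solutions moves only with $L$. Therefore
\[
z_{k+1}=y_k+\sum_{m,j}\sigma_{mj}\cos(\vartheta_{kmj}+\vartheta'_{mj}),\qquad\sigma_{mj}=A2^{-j\beta}|1-e^{\ii2^jz_k}|\,|J_{kmj}|,
\]
where $y_k$, $\sigma_{mj}$ and $\vartheta'_{mj}$ depend only on $L$ and the phases of earlier stages. Here $J_{kmj}$ is the integral of Lemma \ref{Losc}(ii) with $\lambda=2^j$, formed from the increments of $L^{i(k)}$ on the piece. If $|z_k|\le4^{-N}$, then $1-\beta=\alpha/2$ gives
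\[
\sum_{m,j}\sigma_{mj}^2\ge\tfrac14A^2z_k^2\,\Xi_k,\qquad\Xi_k:=\sum_{m,j}2^{j\alpha}|J_{kmj}|^2 .
\]
By Lemma \ref{Losc}(ii), $\Xi_k$ is a sum over $m$ of $N^2$ independent variables, each with mean at least $cN\tau$ and $L^2$-norm at most $CN\tau$. So $\e\Xi_k\ge c$ and $\operatorname{Var}\Xi_k\le CN^{-2}$. By Chebyshev's inequality, the event $\Omega_0=\{\min_k\Xi_k\ge c/2\}$ has probability at least $1-C/N$.

Condition on a path of $L$ in $\Omega_0$, and apply \eqref{neg} at the stages $N,N-1,\dots,1$. This yields
\begin{align*}
\p\Big(\max_{k\le N+1}|z_k|\le4^{-N}\,\Big|\,L\Big)&\le\e\Big[|z_{N+1}|^{-1/4}\mathbf 1_{\{\max_{k\le N}|z_k|\le4^{-N}\}}\,\Big|\,L\Big]\\
&\le(CA^{-1/4})^Nz_1^{-1/4}\le C(CA^{-1/4})^N2^{(N+1)/\rho}.
\end{align*}
Choose $A=A(\rho)$ so large that this tends to $0$. By Fubini's theorem, for large $n$ some deterministic choice of phases gives $\p(Z^*>n^{-\rho})\ge1/2$. Then $\e Z^*\ge n^{-\rho}/2$, and the common approximation has error at least $n^{-\rho}/4$ for one of the two drifts.\qed

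\subsection{Proof of Theorem \ref{T4}}

\emph{Step 1: the drift.} For $k\ge0$ put $s_k=2^{-k}T$ and $\lambda_k=2^{k^2}$, and let $i(k)$ be as above. For $k\ge1$, divide $[s_{k+1},s_k]$ into $2k+1$ pieces of length $\tau_k=s_{k+1}/(2k+1)$. Call the odd-numbered pieces \emph{gaps} and the $k$ even-numbered ones \emph{active}. On an active piece $[r,r+\tau_k]$, set
\[
b(t,x)=A_k\,\phi\Big(\frac{t-r}{\tau_k}\Big)\cos(\lambda_kx_{i(k)})\,\be_{i(k-1)},\qquad A_k=\frac{4^k\lambda_k^{\alpha/2}}{\lambda_{k-1}}=2^{4k-1}\lambda_k^{\alpha/2-1}.
\]
Set $b=0$ at all other times. For $\beta<1-\alpha/2$ and $m\ge0$, the $C_b^\beta$-norm of $\partial_t^mb$ on $[s_{k+1},s_k]$ is at most $C_m\tau_k^{-m}A_k\lambda_k^\beta$, which tends to $0$ as $k\to\infty$. So $b$ has the stated smoothness.

Suppose that there is a strong solution $X=\Psi(L)$. Fix large integers $k_0<k_1$. Let $L'$ be an independent copy of $L$ up to time $s_{k_1+1}$, continued afterwards by the increments of $L$. Put $X'=\Psi(L')$ and $Z=X-X'$, and let $(\cF_t)$ be the filtration of $(L,L')$. Define
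\[
E_k=\big\{\operatorname{dist}\big(\lambda_kZ^{i(k)}_{s_{k+1}},2\pi\mathbb Z\big)\ge k^{-2}\big\}.
\]
The constants below do not depend on $k_0$ or $k_1$.

The interval $[s_{k_1+2},s_{k_1+1}]$ ends with a gap. The increment of $L$ over that gap is added to $Z$, and is independent of the remaining part of $Z_{s_{k_1+1}}$. By Lemma \ref{Losc}(i),
\begin{equation}\label{seed}
\p(E_{k_1}^c)\le Ck_1^{-2}.
\end{equation}

\medskip\noindent\emph{Step 2: the separation passes to the next scale.} We show that
\begin{equation}\label{pass}
\p(E_k\cap E_{k-1}^c)\le Ck^{-2},\qquad k_0<k\le k_1 .
\end{equation}
Write $i=i(k)$, and let $r_1<\dots<r_k$ be the left ends of the active pieces of $[s_{k+1},s_k]$. On this interval, $X^i$ and $X'^i$ both move by the increments of $L^i$ only. Hence
\[
\Upsilon:=\lambda_{k-1}Z^{i(k-1)}_{s_k}=\lambda_{k-1}Z^{i(k-1)}_{s_{k+1}}+\sum_{m=1}^k\Upsilon_m,\qquad\Upsilon_m=\re\big(\zeta e^{\ii\vartheta_m}J_m\big).
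\]
Here
\[
\zeta=\lambda_{k-1}A_k\Big(e^{\ii\lambda_kX^i_{s_{k+1}}}-e^{\ii\lambda_kX'^i_{s_{k+1}}}\Big),\qquad\vartheta_m=\lambda_k\big(L^i_{r_m}-L^i_{s_{k+1}}\big),
\]
and $J_m$ is the integral $J$ of Lemma \ref{Losc}(ii) with $(\lambda,\tau)=(\lambda_k,\tau_k)$, formed from the increments of $L^i$ after $r_m$.

Each active piece is preceded by a gap. Given $\cF_{r_m-\tau_k}$, the phase $\vartheta_m$ is independent of $J_m$. By Lemma \ref{Losc}(i), its conditional law modulo $2\pi$ is within $C2^{-k}$ of the uniform law in total variation. So for every integer $l\ne0$,
\[
\big|\e_{r_m-\tau_k}e^{\ii l\Upsilon_m}-\varrho_l\big|\le C2^{-k},\qquad\varrho_l:=\e\big[\mathcal J_0(lx|J|)\big]\big|_{x=|\zeta|}.
\]
The variable $\varrho_l$ is $\cF_{s_{k+1}}$-measurable. Conditioning successively for $m=k,\dots,1$ gives
\[
|\e_{s_{k+1}}e^{\ii l\Upsilon}|\le|\varrho_l|^k+Ck2^{-k}.
\]

On $E_k$ we have $|\zeta|\ge ck^{-2}4^k\lambda_k^{\alpha/2}$. Lemma \ref{Losc}(ii) and the Paley--Zygmund inequality give $\p(|J|\ge c\tau_k^{1/2}\lambda_k^{-\alpha/2})\ge c$. Since $k^{-2}4^k\tau_k^{1/2}\to\infty$, \eqref{Bessel} shows that $|\varrho_l|\le1-c$ on $E_k$, uniformly in $l\ne0$, once $k_0$ is large.

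Let $M=(k-1)^2$. The Fej\'er kernel $\sum_{|l|<M}(1-|l|/M)e^{\ii lx}$ is non-negative, and it is at least $M/2$ when $\operatorname{dist}(x,2\pi\mathbb Z)\le1/M$. Hence, on $E_k$,
\[
\p(E_{k-1}^c|\cF_{s_{k+1}})\le\frac2M+2\sup_{l\ne0}|\e_{s_{k+1}}e^{\ii l\Upsilon}|\le\frac2M+2(1-c)^k+Ck2^{-k}\le Ck^{-2}.
\]
This proves \eqref{pass}.

\medskip\noindent\emph{Step 3: conclusion.} By \eqref{seed} and \eqref{pass}, we can fix $k_0$ such that $\p(E_{k_0})\ge1/2$ for every $k_1>k_0$. With $s=s_{k_0+1}$, this gives
\begin{equation}\label{sep}
\p\big(|X_s-X'_s|\ge k_0^{-2}\lambda_{k_0}^{-1}\big)\ge1/2\qquad\text{for all }k_1>k_0 .
\end{equation}

On the other hand, let $\mathcal H_{k_1}$ be the $\sigma$-field generated by the increments of $L$ after $s_{k_1+1}$. These $\sigma$-fields increase, and they generate $\sigma(L)$ up to null sets. Let $g(x)=(\arctan x_1,\dots,\arctan x_d)$. The variables $X_s$ and $X'_s$ have the same conditional law given $\mathcal H_{k_1}$. By martingale convergence,
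\[
\e|g(X_s)-g(X'_s)|\le2\,\e\big|g(X_s)-\e[g(X_s)|\mathcal H_{k_1}]\big|\longrightarrow0\qquad(k_1\to\infty).
\]
Thus $X'_s\to X_s$ in probability, which contradicts \eqref{sep}. So there is no strong solution.

Finally, suppose that a subsequence of $(X^{(n)})$ converges uniformly in probability. The limit is c\`adl\`ag and adapted to the completed filtration of $L$. Since $b$ is bounded and continuous, we can pass to the limit in \eqref{EM}. The limit is then a strong solution, which is impossible.\qed

\begin{thebibliography}{99}\small

\bibitem{Ap} D. Applebaum, \emph{L\'evy Processes and Stochastic Calculus}, 2nd ed., Cambridge University Press, 2009.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BWWZ} J. Bao, H. Wang, Y. Wu and D. Zhuang, Randomised Euler--Maruyama method for SDEs with H\"older continuous drift coefficient driven by $\alpha$-stable L\'evy process, arXiv:2507.11429.

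\bibitem{Bu} D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973).

\bibitem{BDG1} O. Butkovsky, K. Dareiotis and M. Gerencs\'er, Approximation of SDEs: a stochastic sewing approach, \emph{Probab. Theory Related Fields} 181 (2021).

\bibitem{BDG2} O. Butkovsky, K. Dareiotis and M. Gerencs\'er, Strong rate of convergence of the Euler scheme for SDEs with irregular drift driven by L\'evy noise, arXiv:2204.12926.

\bibitem{CMP} P.-\'E. Chaudru de Raynal, S. Menozzi and E. Priola, Schauder estimates for drifted fractional operators in the supercritical case, arXiv:1902.02616.

\bibitem{CZZ} Z.-Q. Chen, X. Zhang and G. Zhao, Well-posedness of supercritical SDE driven by L\'evy processes with irregular drifts, arXiv:1709.04632.

\bibitem{DG} K. Dareiotis and M. Gerencs\'er, On the regularisation of the noise for the Euler--Maruyama scheme with irregular drift, \emph{Electron. J. Probab.} 25 (2020).

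\bibitem{EMY} S. Ellinger, T. M\"uller-Gronbach and L. Yaroslavtseva, Sharp lower error bounds for strong approximation of SDEs with a drift coefficient of H\"older or Sobolev regularity using a Weierstra{\ss} scale, arXiv:2504.20728.

\bibitem{HWZ} Z. Hao, M. Wu and X. Zhang, Schauder's estimate for nonlocal kinetic equations and its applications, arXiv:1903.09967.

\bibitem{HR} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs, arXiv:2604.23883.

\bibitem{KS} F. K\"uhn and R. L. Schilling, Strong convergence of the Euler--Maruyama approximation for a class of L\'evy-driven SDEs, \emph{Stochastic Process. Appl.} 129 (2019).

\bibitem{LZ1} Y. Li and G. Zhao, Euler--Maruyama scheme for SDE driven by L\'evy process with H\"older drift, arXiv:2304.13952.

\bibitem{LZ2} Y. Li and G. Zhao, On the Schauder estimates for non-local equations with drift: the supercritical case, arXiv:2608.09051.

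\bibitem{MT} O. Menoukeu Pamen and D. Taguchi, Strong rate of convergence for the Euler--Maruyama approximation of SDEs with H\"older continuous drift coefficient, \emph{Stochastic Process. Appl.} 127 (2017), arXiv:1508.07513.

\bibitem{MX} R. Mikulevi\v{c}ius and F. Xu, On the rate of convergence of strong Euler approximation for SDEs driven by L\'evy processes, arXiv:1608.02303.

\bibitem{MoT} T. Moritoki and D. Taguchi, Strong rate of convergence for the Euler--Maruyama scheme of SDEs with unbounded H\"older continuous drift coefficient, arXiv:2601.04738.

\bibitem{MY} T. M\"uller-Gronbach and L. Yaroslavtseva, Sharp lower error bounds for strong approximation of SDEs with discontinuous drift coefficient by coupling of noise, \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{Pi} R. T. Pierrehumbert, Tracer microstructure in the large-eddy dominated regime, \emph{Chaos Solitons Fractals} 4 (1994).

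\bibitem{Pr} E. Priola, Pathwise uniqueness for singular SDEs driven by stable processes, \emph{Osaka J. Math.} 49 (2012).

\bibitem{SSW} R. L. Schilling, P. Sztonyk and J. Wang, Coupling property and gradient estimates of L\'evy processes via the symbol, \emph{Bernoulli} 18 (2012).

\bibitem{Zv} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, \emph{Math. USSR-Sb.} 22 (1974).

\end{thebibliography}

\end{document}
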